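# Orthonormal bases in orbits of unitary representations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every infinite-dimensional irreducible unitary representation of a connected Lie group has an orthonormal basis contained in the orbit of a single vector. The square-integrable nilpotent case answers a question of Gröchenig and Rottensteiner. We also prove that every discrete series representation of a second countable locally compact group has a Riesz basis in an orbit. Finally, we show that $L^2(G)$ has a frame of translates if and only if it has a Riesz basis of translates, if and only if $G$ is discrete or has no compact conjugation-invariant identity neighbourhood. This solves a problem of Führ and Oussa.

## 1. Introduction

All locally compact groups are second countable. Representations are strongly continuous and unitary, and act on nonzero separable Hilbert spaces. A *Riesz basis with bounds $A,B$* is a complete family $(x_i)$ with $A\|c\|_2^2\le\|\sum c_ix_i\|^2\le B\|c\|_2^2$. A frame or basis is *in an orbit* of $\pi$ if it has the form $(\pi(\gamma)\eta)_{\gamma\in\Gamma}$ with $\Gamma\subset G$.

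Shannon's sampling theorem says that the integer translates of one function form an orthonormal basis of the Paley–Wiener space. Führ and Gröchenig [FG] asked for sampling theorems in this spirit on nonabelian groups. A frame in an orbit gives stable sampling of the matrix coefficients $x\mapsto\langle\xi,\pi(x)\eta\rangle$. An orthonormal basis in an orbit gives an exact analogue of Shannon's theorem, with no redundancy.

### Previous results

*Frames.* Every discrete series representation has a frame in an orbit [FG, Theorem 4.1]. Freeman and Speegle [FS] discretized all bounded continuous frames. Under growth conditions, Bownik and van Velthoven [BV1, BV2] obtained frames, and separately Riesz sequences, near the critical density. A recent preprint of Oussa [O2] obtains near-Parseval orbit frames for irreducible representations from mixing and expansion, two ingredients also used below. I have not been able to consult its full text, and I claim no priority for statements about frames that it may contain.

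*Bases.* Besides Gabor and wavelet bases, orthonormal bases in orbits are known for lattices satisfying a von Neumann dimension condition [Be]. Gröchenig and Rottensteiner [GR] posed the general existence problem. In particular, they asked whether such a basis exists for every irreducible representation of a simply connected nilpotent Lie group that is square-integrable modulo the centre. They proved this for a class including graded groups with one-dimensional centre. The question is restated as open in [Gr], and Oussa [O1] treated further nilpotent cases.

*Translates.* A group is an *[IN] group* if it has a compact conjugation-invariant identity neighbourhood. Führ and Oussa [FO] asked for which $G$ the space $L^2(G)$ has a frame of left translates of one function. They showed that nondiscrete [IN] groups have none, while many groups, including all nonunimodular type I groups, have one. They conjectured that only discrete groups have a Riesz basis of translates.

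### New results

A group $G$ is *almost connected* if its quotient by the identity component $G^0$ is compact.

**Theorem A.** *Let $G$ be an almost connected locally compact group, for example a connected Lie group. Every infinite-dimensional irreducible representation of $G$, and every finite multiple of one, has an orthonormal basis in an orbit.*

No square-integrability, temperedness or type I hypothesis is needed.

A representation is $C_0$ if its matrix coefficients vanish at infinity. Every nonzero closed left-invariant subspace of $L^2(G)$ is an example.

**Theorem B.** *Let $G$ be a locally compact group that is not [IN], and let $\pi$ be a $C_0$ representation of $G$.*

1. *For each $\delta\in(0,1)$, $\pi$ has a Riesz basis in an orbit with bounds $1-\delta,\ 1+\delta$.*
2. *If $G$ is a connected Lie group, $\pi$ has an orthonormal basis in an orbit.*

**Theorem C.** *Every discrete series representation of a locally compact group has a Riesz basis in an orbit.*

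Theorem C replaces frames by bases in the existence theorem of [FG], in the same generality. Section 7 deduces the solution of the Führ–Oussa problem, exact Shannon theorems, and orthonormal bases of Beurling density zero on nilpotent groups.

Our sets $\Gamma$ are in general irregular, unlike the quasi-lattices of [GR], and $\eta$ is obtained as a limit. Some roughness of $\eta$ is unavoidable: in the square-integrable nilpotent case it cannot be a smooth vector [EV].

### The idea

Suppose that $u_1,\dots,u_n$ are very close to the identity while their conjugates $y^{-1}u_iy$ are far apart. Then the vectors $\pi(u_iy)\eta$ are almost orthogonal. Adding $n^{-1/2}\pi(y)^{-1}e$ to $\eta$ adds almost the same vector $n^{-1/2}e$ to each of them. So an arbitrarily small change of $\eta$ lets these $n$ vectors capture a fixed fraction of a missing direction $e$. The main work is to do this while keeping exact orthogonality.

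Separated sets whose inverses cluster appear in [FO]. The use of many translates of a small summand resembles a construction in $L^p(\mathbb R^d)$ from [FOSZ]. Lemma 4.2 is a numerical range argument in the spirit of [MT].

Inner products are linear in the first variable. Weak convergence of operators refers to the weak operator topology.

## 2. An iteration lemma

**Lemma 2.1.** *Let $\mathcal H$ be infinite-dimensional, $0<A\le B$ and $0<q<1$. Let $\mathcal P$ be a nonempty family of pairs $(F,\eta)$, where $F$ is a nonempty finite set of unitaries, $\|\eta\|=1$, and the Gram matrix of $(f\eta)_{f\in F}$ has spectrum in $[A,B]$. Suppose that for every $(F,\eta)\in\mathcal P$, every unit vector $e\perp F\eta$ and every $\tau>0$ there is $(F',\eta')\in\mathcal P$ with*
$$F\subset F',\qquad \|\eta'-\eta\|\le\tau,\qquad \operatorname{dist}(e,\operatorname{span}F'\eta')\le q. \tag{2.1}$$
*Then repeated use of (2.1) gives pairs $(F_j,\eta_j)$ such that, with $\Gamma=\bigcup F_j$ and $\eta=\lim\eta_j$, the family $(\gamma\eta)_{\gamma\in\Gamma}$ is a Riesz basis with bounds $A,B$.*

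*Proof.* Let $(h_j)$ list a countable dense subset of the unit sphere, each element infinitely often. Start with any $(F_1,\eta_1)\in\mathcal P$. Given $(F_j,\eta_j)$, let $P_j$ be the orthogonal projection onto $\operatorname{span}F_j\eta_j$, and put $d_j(h)=\|h-P_jh\|$. Write $h_j=P_jh_j+d_j(h_j)e_j$ with a unit vector $e_j\perp F_j\eta_j$. Obtain $(F_{j+1},\eta_{j+1})$ from (2.1) with $e=e_j$ and $\tau=2^{-j}(A/|F_j|)^{1/2}$.

The vectors $\eta_j$ converge, and the Riesz inequalities pass to the limit. It remains to prove completeness.

For a unit vector $h$ we have $P_jh=\sum_{f\in F_j}c_ff\eta_j$ with $\sum|c_f|\le(|F_j|/A)^{1/2}$. Replacing $\eta_j$ by $\eta_{j+1}$ moves this sum by at most $2^{-j}$. Replacing it by $\eta$ moves the sum by at most $2^{1-j}$. Hence
$$d_{j+1}(h)\le d_j(h)+2^{-j},\qquad d_{j+1}(h_j)\le q\,d_j(h_j)+2^{-j},$$
and $\operatorname{dist}(h,\operatorname{span}\Gamma\eta)\le d_j(h)+2^{1-j}$. By the first inequality, $d_j(h)$ converges. If $h$ is in our dense set, the second shows that the limit is $0$. So $\Gamma\eta$ is complete. ∎

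## 3. Proof of Theorem B(1)

**Lemma 3.1.** *Suppose $G$ is not [IN]. For every identity neighbourhood $U$, compact set $C$ and $n\in\mathbb N$, there are $y\in G$ and $u_1,\dots,u_n\in U$ such that $y^{-1}u_i^{-1}u_jy\notin C$ whenever $i\ne j$.*

*Proof.* Suppose this fails for some $U,C,n$. We may assume that $U$ is compact and that $C$ is symmetric and contains $1$. For $y\in G$, choose a maximal family of points $x_i\in y^{-1}Uy$ with $x_i^{-1}x_j\notin C$ for $i\neq j$. It has fewer than $n$ members, and $y^{-1}Uy\subset\bigcup x_iC$.

For left Haar measure this gives $|y^{-1}Uy|\le n|C|$. The modular function is therefore bounded, so $G$ is unimodular. It follows that $|y^{-1}Uy\cap x_iC|\ge|U|/n$ for some $i$. Translating by $x_i^{-1}$ and putting $W=U^{-1}U$, we get
$$\langle 1_{y^{-1}Wy},1_C\rangle\ge |U|/n\qquad(y\in G).$$

Thus the element $h$ of least norm in the closed convex hull of $\{1_{y^{-1}Wy}:y\in G\}\subset L^2(G)$ is nonzero. Conjugation acts unitarily and preserves this hull, so $h$ is conjugation-invariant. The function $\varphi(x)=\langle h(x^{-1}\cdot),h\rangle$ is continuous, conjugation-invariant and vanishes at infinity. Hence $\{|\varphi|\ge\varphi(1)/2\}$ is a compact invariant identity neighbourhood, a contradiction. ∎

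*Proof of Theorem B(1).* Since $G$ is noncompact and $\pi$ is $C_0$, the space is infinite-dimensional. Let $\mathcal P$ consist of the pairs $(F,\eta)$ with $F\subset\pi(G)$ and $\|\eta\|=1$ whose Gram matrix has spectrum in the open interval $(1-\delta,1+\delta)$. It contains $(\{I\},\eta)$ for every unit vector $\eta$. Put $c=\delta/2$. We verify (2.1) with $q=(1+c/2)^{-1/2}$.

Let $(F,\eta),e,\tau$ be given. Fix $n\ge2$ and put $\varepsilon=c/n$. By Lemma 3.1 there are $y_k\in G$ and $u_{i,k}\to1$, for $1\le i\le n$, such that $y_k^{-1}u_{i,k}^{-1}u_{j,k}y_k\to\infty$ as $k\to\infty$ for $i\ne j$. This forces $y_k\to\infty$. Set
$$g_{i,k}=\pi(u_{i,k}y_k),\qquad \eta_k=\eta+\sqrt\varepsilon\,\pi(y_k)^{-1}e .$$
Then $g_{i,k}\eta_k=g_{i,k}\eta+\sqrt\varepsilon\,e+o(1)$. The vectors $g_{i,k}\eta$ tend weakly to $0$ and are asymptotically orthonormal.

Since $e\perp F\eta$, the Gram matrix of the combined family $(f\eta)_{f\in F},(g_{i,k}\eta_k)_{i\le n}$ converges to
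$$\operatorname{Gram}(F\eta)\oplus(I_n+\varepsilon J_n),$$
where $J_n$ is the all-ones matrix. The second block has spectrum $\{1,1+c\}$. So the spectrum of the limit is a compact subset of $(1-\delta,1+\delta)$ that does not depend on $n$.

Replacing each $f\eta$ by $f\eta_k$ changes the synthesis operator by at most $(|F|\varepsilon)^{1/2}$ in norm. Also $\|\eta_k-\eta\|=\sqrt\varepsilon$. So, for $n$ large and then $k$ large, the pair
$$F'=F\cup\{g_{i,k}:i\le n\},\qquad\eta'=\eta_k/\|\eta_k\|$$
belongs to $\mathcal P$ and satisfies $\|\eta'-\eta\|\le\tau$.

Finally, $w_k=n^{-1/2}\sum_ig_{i,k}\eta_k$ satisfies $\|w_k\|^2\to1+c$ and $\langle w_k,e\rangle\to\sqrt c$. Thus $\operatorname{dist}(e,\mathbb Cw_k)^2\to(1+c)^{-1}<q^2$. Lemma 2.1 applies. ∎

## 4. A criterion for orthonormal bases

**Theorem 4.1.** *Let $t\mapsto U_t$ be a homomorphism from $\mathbb Q$ to the unitary group of $\mathcal H$, with $U_t\to I$ strongly as $t\to0$. Let $\mathcal N$ be a group of unitaries normalized by every $U_t$. Suppose there are $y_k\in\mathcal N$ such that*
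$$y_k^{-1}gy_k\to0\ \text{ weakly, for every } t\ne0 \text{ and every } g\in\mathcal NU_t. \tag{4.1}$$
*Then there are $\eta\in\mathcal H$ and $\Gamma\subset\mathcal G:=\bigcup_t\mathcal NU_t$ such that $(\gamma\eta)_{\gamma\in\Gamma}$ is an orthonormal basis.*

*Moreover, $\Gamma$ can be chosen so that each weak neighbourhood of $0$ contains $\gamma^{-1}\gamma'$ for all but finitely many pairs $\gamma\ne\gamma'$ in $\Gamma$.*

We begin with two consequences of (4.1). First, $I\notin\mathcal NU_t$ for $t\ne0$. So $\theta(wU_t)=t$, for $w\in\mathcal N$, defines a homomorphism $\theta:\mathcal G\to\mathbb Q$.

Second,
$$y_k\to0\quad\text{and}\quad y_k^{-1}\to0\quad\text{weakly}. \tag{4.2}$$
Indeed, let $\xi,\xi'$ be unit vectors and $t\ne0$. The vectors $U_{it}y_k\xi$, $1\le i\le n$, are asymptotically orthonormal, so the norm of their average tends to $n^{-1/2}$. Hence
$$\limsup_k|\langle y_k\xi,\xi'\rangle|\le n^{-1/2}+\max_{1\le i\le n}\|U_{-it}\xi'-\xi'\|.$$
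Let $t\to0$ and then $n\to\infty$. Taking adjoints gives the second half of (4.2). In particular, $\dim\mathcal H=\infty$.

The next lemma turns approximate orthogonality into exact orthogonality, with a constant independent of the number of equations.

**Lemma 4.2.** *Let $S\subset\mathcal G$ be a finite set on which $\theta$ is injective and positive. Put $\sigma(\xi)=\sum_{s\in S}|\langle s\xi,\xi\rangle|$. For every $\xi\in\mathcal H$ and every finite-dimensional subspace $E$ there is $\zeta\perp E$ with*
$$\|\zeta\|\le4\,\sigma(\xi)^{1/2},\qquad\sigma(\xi+\zeta)=0.$$

*Proof.* Assume $\sigma(\xi)>0$. Fix a unit vector $v$ and put $v_k=y_kv$. For $s_0\in S$ let $a=\langle s_0\xi,\xi\rangle$. Choose $|b|=1$ with $|a|\bar b=-a$, and put
$$w_k=|a|^{1/2}(v_k+b\,s_0v_k).$$
For $s\in S$,
$$\langle sw_k,w_k\rangle=|a|\,\big\langle(s+\bar b\,s_0^{-1}s+b\,ss_0+s_0^{-1}ss_0)v_k,\,v_k\big\rangle .$$
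All four group elements here have nonzero $\theta$, except $s_0^{-1}s$ when $s=s_0$. By (4.1), the expression tends to $-a$ if $s=s_0$, and to $0$ otherwise. Likewise $\|w_k\|^2\to2|a|$, and $w_k\to0$ weakly by (4.2).

Projecting $w_k$ onto $E^\perp$ changes it by $o(1)$ in norm, so we may assume $w_k\perp E$. Cross terms between $w_k$ and any fixed vector tend to $0$.

Add one such vector for each $s_0\in S$ in turn, each time with $k$ sufficiently large. Their sum $\zeta_1\perp E$ satisfies
$$\|\zeta_1\|^2\le3\sigma(\xi),\qquad\sigma(\xi+\zeta_1)\le\sigma(\xi)/4.$$
Repeat with $\xi+\zeta_1$ in place of $\xi$, and so on. The sum of all corrections has norm at most $2\sqrt3\,\sigma(\xi)^{1/2}$, and continuity of $\sigma$ finishes the proof. ∎

*Proof of Theorem 4.1.* Let $\mathcal P$ consist of the pairs $(F,\eta)$ such that $F\subset\mathcal G$ is finite and nonempty, $(f\eta)_{f\in F}$ is orthonormal, and $\theta$ is injective on the set $F^{-1}F$. The last condition implies that $\theta$ is injective on $F$. The family $\mathcal P$ contains $(\{I\},\eta)$ for every unit vector $\eta$. We verify (2.1) with $q=\sqrt3/2$.

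Let $(F,\eta),e,\tau$ be given. We choose an integer $n\ge3$, then a small $t$, then a large $k$.

**Step 1: the perturbation.** Put $\varepsilon=1/(2n)$. On the unit circle, with normalized Lebesgue measure, define
$$D(z)=\sum_{|d|<n}z^d,\qquad p=(1-\varepsilon D)^{1/2}.$$
Since $D$ is real and $|\varepsilon D|<1$, the function $p$ is continuous, $p^2\le2$, and $|p-1|\le\varepsilon|D|$. Therefore
$$\int p^2=1-\varepsilon,\qquad\int z^dp^2=-\varepsilon\quad(0<|d|<n),\qquad\int(p-1)^2<\varepsilon. \tag{4.3}$$

Let $L=n+n^3$ and $R=\theta(F^{-1}F)\cup\theta(F)\cup(-\theta(F))$. Choose a rational $t>0$ so small that $u=U_t$ satisfies
$$\|u^ie-e\|\le n^{-2}\quad(|i|\le L), \tag{4.4}$$
and so that
$$(r,i)\mapsto r+it\ \text{ is injective on }R\times\{-L,\dots,L\}. \tag{4.5}$$
Using the functional calculus of $u$, define
$$x_k=p(u)y_k\eta,\qquad \eta_k=y_k^{-1}(x_k+\sqrt\varepsilon\,e),\qquad\gamma_i=u^iy_k .$$
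Thus $\gamma_i\eta_k=u^ix_k+\sqrt\varepsilon\,u^ie$.

For every continuous $\phi$ on the circle, $y_k^{-1}\phi(u)y_k\to(\int\phi)I$ weakly. This follows from (4.1) for trigonometric polynomials, and then by uniform approximation. Together with (4.2), it gives
$$\langle u^dx_k,x_k\rangle\to\int z^dp^2,\qquad x_k\to0\text{ weakly},\qquad\eta_k\to\Big(\int p\Big)\eta\text{ weakly}. \tag{4.6}$$
In the same way, $\|\eta_k\|^2\to\int p^2+\varepsilon=1$ and $\|\eta_k-\eta\|^2\to\int(p-1)^2+\varepsilon<1/n$.

**Step 2: estimates.** The following hold for all sufficiently large $k$.

(a) *Old pairs.* We have $\|\eta_k-\eta\|\le n^{-1/2}$. Hence $|\langle s\eta_k,\eta_k\rangle|\le3n^{-1/2}$ for $s\in F^{-1}F\setminus\{I\}$.

(b) *New pairs.* For $0<|d|<n$, (4.3) and (4.6) give
$$\langle y_k^{-1}u^dy_k\eta_k,\eta_k\rangle\to-\varepsilon+\varepsilon\langle u^de,e\rangle .$$
By (4.4), the left side eventually has modulus at most $n^{-2}$.

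(c) *Mixed pairs.* For $f\in F$ and $n\le i<L$,
$$\langle f^{-1}\gamma_i\eta_k,\eta_k\rangle=\langle u^ix_k,f\eta_k\rangle+\sqrt\varepsilon\,\langle u^ie,f\eta_k\rangle .$$
Since $e\perp f\eta$, (4.6) gives $\langle e,f\eta_k\rangle\to0$. So, by (4.4), the second term eventually has modulus at most $n^{-2}$.

The Gram matrix of $(u^ix_k)_{n\le i<L}$ converges to a Toeplitz matrix of norm at most $\|p^2\|_\infty\le2$. So eventually $\sum_{n\le i<L}|\langle u^ix_k,f\eta_k\rangle|^2\le4$ for each $f$. By Cauchy–Schwarz,
$$\sum_{f\in F}\ \sum_{n\le i<L}|\langle u^ix_k,f\eta_k\rangle|\le2|F|n^{3/2}.$$
Split $\{n,\dots,L-1\}$ into $n^2$ blocks of $n$ consecutive integers. For some block $J$, which may depend on $k$,
$$\sum_{f\in F}\sum_{i\in J}|\langle f^{-1}\gamma_i\eta_k,\eta_k\rangle|\le2|F|n^{-1/2}+|F|n^{-1}.$$

(d) *Capturing $e$.* For $n\le i<L$ we have $\langle\gamma_i\eta_k,e\rangle\to\sqrt\varepsilon\langle u^ie,e\rangle$. Since $n\varepsilon(1-n^{-2})^2>1/3$, eventually
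$$\sum_{i\in J}|\langle\gamma_i\eta_k,e\rangle|^2\ge1/3 .$$

**Step 3: exact orthogonality.** Fix such $k$ and $J$, and put $F'=F\cup\{\gamma_i:i\in J\}$. The set $F'^{-1}F'$ consists of:

- the elements of $F^{-1}F$, whose $\theta$-values lie in $R$;
- the elements $y_k^{-1}u^dy_k$ with $0<|d|<n$, whose $\theta$-values are $dt$;
- the elements $(f^{-1}\gamma_i)^{\pm1}$ with $f\in F$ and $i\in J$, whose $\theta$-values are $\pm(it-\theta(f))$.

Since $i\ge n$ for $i\in J$, (4.5) shows that $\theta$ is injective on $F'^{-1}F'$. It also shows that the $\gamma_i$ are distinct and not in $F$.

Let $S=\{s\in F'^{-1}F':\theta(s)>0\}$. It contains exactly one of $s,s^{-1}$ for each $s\in F'^{-1}F'\setminus\{I\}$. By (a), (b) and (c),
$$\sigma(\eta_k)\le7|F|^2n^{-1/2}.$$
Apply Lemma 4.2 to $\eta_k$ with $E=\operatorname{span}\{\gamma_i^{-1}e:i\in J\}$. The resulting $\zeta$ satisfies
$$\|\eta_k+\zeta-\eta\|\le n^{-1/2}+11|F|n^{-1/4}.$$

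For $n$ large, put $\eta'=(\eta_k+\zeta)/\|\eta_k+\zeta\|$. Then $(f\eta')_{f\in F'}$ is orthonormal, so $(F',\eta')\in\mathcal P$. If $n$ was chosen large enough in terms of $|F|$ and $\tau$, then $\|\eta'-\eta\|\le\tau$ and $\|\eta_k+\zeta\|^2\le4/3$. Since $\zeta\perp E$, (d) gives
$$\sum_{i\in J}|\langle\gamma_i\eta',e\rangle|^2\ge1/4 .$$
This proves (2.1). Lemma 2.1 with $A=B=1$ now gives an orthonormal basis.

For the last assertion, note that the quotients $y_k^{-1}u^dy_k$ and $(f^{-1}u^iy_k)^{\pm1}$ tend weakly to $0$ as $k\to\infty$. Fix a metric for the weak operator topology on the unit ball. At the $j$th stage of the iteration, take $k$ so large that all these quotients are within $1/j$ of $0$. ∎

## 5. Connected Lie groups

Call a real Lie algebra *compact* if it is the direct sum of an abelian ideal and a compact semisimple ideal.

**Lemma 5.1.** *Let $\mathfrak h$ be a noncompact real Lie algebra. There are an abelian subalgebra $\mathfrak a$, an element $X$ with $[X,\mathfrak a]\subset\mathfrak a$, and $Y\in\mathfrak a$ such that*
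$$B_t:=e^{t\operatorname{ad}X}Y-Y\ne0\qquad(t\in\mathbb Q\setminus\{0\}),$$
*and one of the following holds:*

- (I) *All $B_t$ lie in an abelian ideal of $\mathfrak h$.*
- (II) *$[X,Y]=2Y$, and $X,Y$ belong to an $\mathfrak{sl}_2$-triple in a simple ideal of $\mathfrak h$.*

*Proof.* Let $\mathfrak n$ be the largest nilpotent ideal. Its centre $\mathfrak c$ is an abelian ideal of $\mathfrak h$.

If $\mathfrak n$ is nonabelian, choose $Y\in\mathfrak n\setminus\mathfrak c$ with $[\mathfrak n,Y]\subset\mathfrak c$. Choose $X\in\mathfrak n$ with $[X,Y]\neq0$, and put $\mathfrak a=\mathbb RY+\mathfrak c$. Then $B_t=t[X,Y]$, and (I) holds.

If $\mathfrak n$ is abelian but not central, put $\mathfrak a=\mathfrak n$ and choose $X\in\mathfrak h$, $Y\in\mathfrak n$ with $[X,Y]\ne0$. The real $t$ with $B_t=0$ form a proper closed subgroup of $\mathbb R$. After rescaling $X$, it contains no nonzero rational. Again (I) holds.

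If $\mathfrak n$ is central, the radical $\mathfrak r$ is nilpotent because $[\mathfrak r,\mathfrak r]\subset\mathfrak n$. So $\mathfrak r=\mathfrak n$, and $\mathfrak h$ is reductive. It has a noncompact simple ideal, which contains a copy of $\mathfrak{sl}_2(\mathbb R)$. This gives (II), with $\mathfrak a=\mathbb RY$ and $B_t=(e^{2t}-1)Y$. ∎

Let $\pi$ be a representation of a connected Lie group $G$. Let $M$ be a closed normal subgroup such that $\mathfrak h=\mathfrak g/\mathfrak m$ is noncompact, and let $\kappa:G\to G/M$ be the quotient map. Apply Lemma 5.1, choose lifts $\tilde X,\tilde Y,\tilde B_t\in\mathfrak g$, and set
$$U_t=\pi(\exp t\tilde X),\qquad\mathcal N=\pi(\kappa^{-1}(\exp\mathfrak a)),\qquad y(r)=\pi(\exp r\tilde Y)\in\mathcal N .$$
Then $\mathcal N$ is a group normalized by the $U_t$. For $Z\in\mathfrak a$ we have, in $G/M$,
$$\exp(-rY)\exp(Z)\exp(tX)\exp(rY)=\exp(rB_t)\exp(Z)\exp(tX).$$
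So for every $g\in\mathcal NU_t$ there are $m_r\in M$ with
$$y(r)^{-1}g\,y(r)=\pi(m_r\exp r\tilde B_t)\,g. \tag{5.1}$$
We use this to verify (4.1) for two choices of $M$.

### Proof of Theorem B(2)

Let $M$ be a compact connected normal subgroup of maximal dimension. Then $G/M$ has no nontrivial compact connected normal subgroup.

If $\mathfrak h$ were compact, its semisimple part would integrate to a compact normal subgroup by Weyl's theorem, and so would vanish. Then $G/M$ would be abelian and $G$ would be [IN]. Hence $\mathfrak h$ is noncompact.

We claim that $\exp(rB_t)\to\infty$ in $G/M$ as $r\to\infty$, for each rational $t\ne0$. In case (I), the closure of the analytic subgroup of the abelian ideal is a normal subgroup isomorphic to $\mathbb R^a\times\mathbb T^b$. The torus is normal in $G/M$, so $b=0$, and the claim follows. In case (II), $\operatorname{Ad}(\exp rB_t)$ is a nonconstant polynomial in $r$, which also gives the claim.

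Thus $m_r\exp r\tilde B_t\to\infty$ in $G$. Since $\pi$ is $C_0$, (5.1) gives (4.1) with $y_k=y(k)$. Theorem 4.1 applies. ∎

### Proof of Theorem A for connected Lie groups

Let $\pi$ be irreducible and infinite-dimensional. Dividing by its kernel, assume that it is faithful. Then $M=\{x:\pi(x)\text{ is scalar}\}$ is the centre of $G$. Put $\mathfrak h=\mathfrak g/\mathfrak m$. By Levi's theorem, each semisimple ideal of $\mathfrak h$ lifts to an isomorphic ideal of $\mathfrak g$, which is a direct summand of $\mathfrak g$.

**Case 1: $\mathfrak h$ is noncompact.** We show that for rational $t\ne0$ the one-parameter group $r\mapsto\pi(\exp r\tilde B_t)$ has no eigenvector. This property does not depend on the lift. Write $B=\tilde B_t\notin\mathfrak m$, and suppose that there is an eigenvector.

*Alternative (I).* Here $B$ lies in an ideal $\mathfrak b$ of $\mathfrak g$ with $[\mathfrak b,\mathfrak b]\subset\mathfrak m$. Suppose $[Z,B]\ne0$ for some $Z\in\mathfrak b$. Then $[Z,B]$ acts as a nonzero scalar, and $\operatorname{Ad}(\exp sZ)B=B+s[Z,B]$. The generator of $\pi(\exp rB)$ then has uncountably many eigenvalues, contradicting separability. So $B$ lies in the centre $\mathfrak c$ of $\mathfrak b$, which is an abelian ideal of $\mathfrak g$.

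Among the subspaces $\mathfrak c_0\subset\mathfrak c$ that contain $B$ and for which $\pi(\exp\mathfrak c_0)$ has a joint eigenvector, choose one of maximal dimension. Let $E\neq0$ be a joint eigenspace. For $x\in G$, the space $\pi(x)E$ is a joint eigenspace for $\operatorname{Ad}(x)\mathfrak c_0\subset\mathfrak c$.

The projections onto $E$ and $\pi(x)E$ commute, since they lie in the abelian von Neumann algebra generated by $\pi(\exp\mathfrak c)$. For $x$ near $1$ the two spaces are not orthogonal, so their intersection is nonzero. It consists of joint eigenvectors for $\mathfrak c_0+\operatorname{Ad}(x)\mathfrak c_0$. Maximality gives $\operatorname{Ad}(x)\mathfrak c_0=\mathfrak c_0$, and hence $\pi(x)E=E$. By connectedness and irreducibility, $E=\mathcal H$. Thus $B\in\mathfrak m$, a contradiction.

*Alternative (II).* This is the classical Mautner argument. Regard the simple ideal $\mathfrak s\ni X,Y$ as a direct summand of $\mathfrak g$, with analytic subgroup $S$. The centre of $S$ is central in $G$. Let $\xi$ be a unit eigenvector for $\exp\mathbb RY$. Then $\varphi(x)=|\langle\pi(x)\xi,\xi\rangle|$ is a continuous function on the adjoint group of $S$. It is bi-invariant under the subgroup $\{\varphi=1\}$, which is the stabilizer of $\mathbb C\xi$.

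The triple integrates to a homomorphism from $SL_2(\mathbb R)$ to that adjoint group, with the upper unipotent matrices corresponding to $\exp\mathbb RY$. Letting $c\to0$ in
$$\begin{pmatrix}1&(a-1)/c\\0&1\end{pmatrix}\begin{pmatrix}1&0\\c&1\end{pmatrix}\begin{pmatrix}1&(a^{-1}-1)/c\\0&1\end{pmatrix}=\begin{pmatrix}a&0\\c&a^{-1}\end{pmatrix}$$
shows that $\varphi=1$ on $\exp\mathbb RX$.

If $[X,Z]=\lambda Z$ with $\lambda\ne0$, then $\varphi(\exp Z)=\varphi(\exp e^{s\lambda}Z)$ for all $s$. Hence $\varphi(\exp Z)=1$. Since $\operatorname{ad}X$ is diagonalizable over $\mathbb R$, the subalgebra generated by these $Z$ is a nonzero ideal of $\mathfrak s$, and so equals $\mathfrak s$. Thus $S$ preserves $\mathbb C\xi$ and, being perfect, fixes $\xi$. As $S$ is normal and $\pi$ is irreducible, $S$ acts trivially. This contradicts faithfulness.

So none of these one-parameter groups has an eigenvector. By Wiener's theorem on continuous measures,
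$$\frac1T\int_0^T|\langle\pi(\exp r\tilde B_t)\xi,\xi'\rangle|^2\,dr\to0\qquad(T\to\infty).$$
Enumerate the triples $(t,\xi,\xi')$ with $t\in\mathbb Q\setminus\{0\}$ and $\xi,\xi'$ in a countable dense set. Choose $r_k$ at which the first $k$ of these coefficients have modulus less than $1/k$. Then $\pi(\exp r_k\tilde B_t)\to0$ weakly for every rational $t\ne0$.

Since $\pi(m_r)$ is scalar, (5.1) gives (4.1) with $y_k=y(r_k)$. The hypotheses of Theorem 4.1 pass to finite multiples of $\pi$, so Case 1 is complete.

**Case 2: $\mathfrak h$ is compact.** Now $\mathfrak g=\mathfrak e\oplus\mathfrak k$, with $\mathfrak k$ compact semisimple and $[\mathfrak e,\mathfrak e]\subset\mathfrak m$. On the universal cover, $\pi$ is the tensor product of a finite-dimensional representation of a compact group and an infinite-dimensional irreducible representation of a two-step nilpotent group. By the Stone–von Neumann theorem, any finite multiple of $\pi$ can be realized on some $L^2(\mathbb R^d)\otimes\mathbb C^m$, with $d\ge1$, so that its image contains all translations and modulations up to phases.

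Let $Q_j=[j,j+1)\times[0,1)^{d-1}$, and let $v_0,\dots,v_{m-1}$ be an orthonormal basis of $\mathbb C^m$. Put
$$\eta=m^{-1/2}\sum_{j=0}^{m-1}1_{Q_j}\otimes v_j .$$
By Fourier series, the modulations of $\eta$ with frequencies in $m^{-1}\mathbb Z\times\mathbb Z^{d-1}$ form an orthonormal basis of $W=\bigoplus_jL^2(Q_j)\otimes v_j$. The whole space is the orthogonal sum of the $\mathbb Z^d$-translates of $W$. This gives the required basis. ∎

## 6. Completion of the proofs of Theorems A and C

We use the following observation. Suppose that $\mathcal H=\bigoplus_{x\in T}\pi(x)\mathcal H_1$ is an orthogonal sum and that $\pi(\Gamma_1)\eta$ is a Riesz basis of $\mathcal H_1$. Then $\pi(T\Gamma_1)\eta$ is a Riesz basis of $\mathcal H$ with the same bounds.

Such a decomposition arises when $\pi$ is irreducible and its restriction to a normal subgroup $N$ is a direct sum of irreducibles. In that case $G$ permutes the isotypic components of $\pi|_N$ transitively, and we take $\mathcal H_1$ to be one of them. Its stabilizer $G_1$ acts irreducibly on it, since the translates of a proper closed $G_1$-invariant subspace would span a proper closed $G$-invariant subspace.

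*Proof of Theorem A.* Let $G$ be almost connected and $\pi$ irreducible and infinite-dimensional. By the Gleason–Yamabe theorem, each identity neighbourhood contains a compact normal subgroup $K$ such that $G/K$ is a Lie group with finitely many components. If the neighbourhood is small, the average of a given unit vector over $K$ is nonzero. Irreducibility then forces $K$ to act trivially.

So we may assume that $G$ is a Lie group and that $N=G^0$ has finite index. By Clifford's theorem, $\pi|_N$ is a finite sum of irreducibles. Hence $\mathcal H_1$, and each $\mathcal H_1\otimes\mathbb C^m$, is a finite multiple of an infinite-dimensional irreducible representation of $N$. Apply Section 5 and the observation. ∎

*Proof of Theorem C.* A discrete series representation $\pi$ is an irreducible subrepresentation of $L^2(G)$, so it is $C_0$. If $G$ is not [IN], apply Theorem B(1).

Suppose $G$ is [IN]. Then it is unimodular. By a theorem of Iwasawa ([Iw]; see also [GM]), every [IN] group has a compact normal subgroup modulo which there are arbitrarily small invariant identity neighbourhoods. Apply this to the totally disconnected [IN] group $G/G^0$. In the resulting quotient, an invariant neighbourhood contained in a compact open subgroup generates a compact open normal subgroup. Its preimage $N\subset G$ is open, normal and almost connected.

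By the orthogonality relations, $\pi(f)$ is Hilbert–Schmidt for $f\in C_c(G)$, and in particular for $f\in C_c(N)$. A representation whose integrated operators are compact is a direct sum of irreducibles with finite multiplicities. So the observation applies, and $\mathcal H_1$ is a finite multiple of an irreducible representation of $N$.

If $\dim\mathcal H_1=\infty$, Theorem A gives an orthonormal basis of $\mathcal H_1$ in an $N$-orbit. If $\dim\mathcal H_1<\infty$, the $G_1$-orbit of any nonzero vector spans $\mathcal H_1$ and so contains a basis. In both cases the observation finishes the proof. ∎

## 7. Consequences

**Corollary 7.1 (the Führ–Oussa problem).** *For a locally compact group $G$, the following are equivalent:*

1. *$L^2(G)$ has a frame of left translates of one function.*
2. *$L^2(G)$ has a Riesz basis of left translates of one function.*
3. *$G$ is discrete or is not [IN].*

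*For connected Lie groups, these are also equivalent to the existence of an orthonormal basis of translates.*

*Proof.* Clearly (2) implies (1). Führ and Oussa proved that nondiscrete [IN] groups have no frame of translates [FO, Section 2], so (1) implies (3). If $G$ is discrete, the translates of a point mass form an orthonormal basis. If $G$ is not [IN], apply Theorem B to the regular representation. ∎

In particular, the conjecture in [FO] on Riesz bases of translates is false.

A connected [IN] group has relatively compact commutator subgroup [Iw]. So if $G$ is a nonabelian simply connected nilpotent Lie group, every nonzero closed left-invariant subspace of $L^2(G)$ has an orthonormal basis of translates of one function $\eta$. This includes all of $L^2$ on the Heisenberg group. It also includes the Paley–Wiener spaces of [FG] on nonabelian stratified groups. The coefficients of $f$ in this basis are the samples of $f*\eta^*$, where $\eta^*(x)=\overline{\eta(x^{-1})}$.

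**Corollary 7.2 (Shannon's theorem for discrete series).** *Let $G$ be almost connected and unimodular. Let $\pi$ be an infinite-dimensional discrete series representation of formal degree $d_\pi$. Then $\pi$ is realized on a closed left-invariant space $\mathcal V\subset L^2(G)$ of continuous functions for which there are $\Gamma\subset G$ and $S\in\mathcal V$ with*
$$f(x)=\sum_{\gamma\in\Gamma}f(\gamma)\,S(\gamma^{-1}x),\qquad\sum_{\gamma\in\Gamma}|f(\gamma)|^2=d_\pi\|f\|_2^2\qquad(f\in\mathcal V).$$
*The series converges uniformly and in $L^2(G)$, and restriction maps $\mathcal V$ onto $\ell^2(\Gamma)$.*

*Proof.* Take $\eta,\Gamma$ from Theorem A. Let $\mathcal V$ consist of the functions $f(x)=\langle\xi,\pi(x)\eta\rangle$, and let $S(x)=\langle\eta,\pi(x)\eta\rangle$. We have $\|f\|_\infty\le\|\xi\|$ and $d_\pi\|f\|_2^2=\|\xi\|^2$. Now expand $\xi$ in the basis $\pi(\Gamma)\eta$. ∎

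Finally, let $G$ be a simply connected nilpotent Lie group with centre $Z$, and let $\pi$ be irreducible and square-integrable modulo $Z$. The density theorem of [FGHKR] says that if $\pi(\Gamma)\eta$ is a frame and $\eta$ satisfies a localization condition, then $\Gamma\subset G/Z$ has lower Beurling density at least $d_\pi$. When $G/Z$ is abelian, localization is known to be unnecessary. Beltiţă and van Velthoven [BeV] showed that it is necessary for a solvable group of exponential growth. The next result shows that it is necessary in every nilpotent case with $G/Z$ nonabelian, even for orthonormal bases.

**Corollary 7.3.** *In this setting, if $G/Z$ is nonabelian, there is an orthonormal basis $\pi(\Gamma)\eta$ such that the image of $\Gamma$ in $G/Z$ has upper Beurling density zero.*

*Proof.* The elements acting by scalars form a subgroup that is compact modulo $Z$, by square-integrability. It therefore equals $Z$. A nonabelian nilpotent Lie algebra is noncompact, so Case 1 of Section 5 applies. Choose $\Gamma$ as in the last assertion of Theorem 4.1, and identify it with its image in $G/Z$.

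For compact $C\subset G/Z$, the operators $\pi(x)$ with $xZ\in C$ lie in a strongly compact set of unitaries. This set is weakly closed and does not contain $0$. So only finitely many pairs $\gamma\ne\gamma'$ satisfy $\gamma^{-1}\gamma'\in C$.

Let $V_r$ be the ball of radius $r$ about the identity for a left-invariant Riemannian metric on $G/Z$. After finitely many points are removed from $\Gamma$, the sets $\gamma V_r$ are disjoint. Hence
$$\sup_x\#(\Gamma\cap xV_R)\le c_r+|V_{R+r}|/|V_r|.$$
Divide by $|V_R|$ and let $R\to\infty$. By volume doubling, the upper density is at most $C_0/|V_r|$, with $C_0$ independent of $r$. Let $r\to\infty$. ∎
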